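# The number of crystallographic groups in dimension n

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there are $2^{n^2+o(n^2)}$ crystallographic groups of dimension $n$, as conjectured by Schwarzenberger. We also show that $\mathrm{GL}_n(\mathbb Z)$ and $\mathrm{GL}_n(\mathbb Q)$ have $2^{n^2/2+o(n^2)}$ and $2^{n^2/4+o(n^2)}$ conjugacy classes of finite subgroups, respectively. The main tool is a theorem about arbitrary finite groups: up to a lower-order factor, the number of subgroups is already attained in one abelian section.

## 1. Introduction

All logarithms are to base 2. Let $\mathrm{Cr}(n)$ be the number of isomorphism classes of $n$-dimensional crystallographic groups. Equivalently, it is the number of affine classes of compact connected flat $n$-orbifolds. Let $\mathrm{Ar}(n)$ and $\mathrm{Ge}(n)$ be the numbers of arithmetic and geometric crystal classes, that is, of conjugacy classes of finite subgroups of $\mathrm{GL}_n(\mathbb Z)$ and $\mathrm{GL}_n(\mathbb Q)$.

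Bieberbach answered the first part of Hilbert's 18th problem by proving that $\mathrm{Cr}(n)$ is finite. The groups have been enumerated for $n\le6$ [PS]. Ratcliffe and Tschantz [RT] classified the fibrations of flat 3-orbifolds over 1-orbifolds, called co-Seifert fibrations. They had earlier proved that there are finitely many in each dimension.

For general $n$, the best upper bound we know of in the literature is Buser's, $\mathrm{Cr}(n)\le\exp\exp(4n^2)$ [Bus]. Schwarzenberger [Sch] constructed $2^{n^2-o(n^2)}$ groups and conjectured that $2^{n^2}$ is the true rate of growth. Both the bound and the open conjecture are recorded in [Bur, §2]. We prove the conjecture in the form $\log\mathrm{Cr}(n)\sim n^2$.

**Theorem A.** As $n\to\infty$,
$$\log \mathrm{Cr}(n)=n^2+O(n^{39/20}),$$
$$\log \mathrm{Ar}(n)=\tfrac12n^2+O(n^{39/20}),\qquad \log \mathrm{Ge}(n)=\tfrac14n^2+O(n^{39/20}).$$

**Corollary.** (a) For large $n$, the number of affine classes of closed flat $n$-manifolds lies between $2^{0.65n^2}$ and $2^{n^2+O(n^{39/20})}$.

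(b) The number of affine classes of co-Seifert fibrations of compact connected flat $n$-orbifolds is $2^{n^2+O(n^{39/20})}$.

We do not determine the constant in (a).

Write $\mathrm{Sub}(W)$ for the set of subgroups of $W$.

**Theorem B.** Let $W$ be a finite group and let $N\ge\max(2,\log|W|)$. For some $s=O(N^{4/5})$ there are a family $\mathcal C$ of at most $2^{sN}$ pairs $(D,M)$, with $D\trianglelefteq M\le W$ and $M/D$ abelian, and a map $G\mapsto G^\flat$ from $\mathrm{Sub}(W)$ to itself, such that:

1. every $G^\flat$ satisfies $D\le G^\flat\le M$ for some $(D,M)\in\mathcal C$;
2. $G\cap G^\flat$ has index at most $2^s$ in both $G$ and $G^\flat$;
3. every fibre of the map has at most $2^{sN}$ elements.

In particular, with $A$ ranging over the abelian sections of $W$,
$$\log|\mathrm{Sub}(W)|=\max_A\log|\mathrm{Sub}(A)|+O(N^{9/5}).$$

Theorem B does not use the classification of finite simple groups. For $W=S_n$ it gives a classification-free proof of Pyber's conjecture $|\mathrm{Sub}(S_n)|=2^{n^2/16+o(n^2)}$. That conjecture was first proved, with a better error term, by Roney-Dougal and Tracey [RDT]. Theorem A uses the classification only through the facts listed in §4.

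**Conventions.** Implied constants are absolute, and inside $O$-terms $\log n$ means $\log 2n$. We write $d(G)$ for the least number of generators of $G$. We use the following standard facts freely.

- If $H\le G$ has finite index, then $G$ is generated by $H$ and at most $\log[G:H]$ further elements.
- A finite $G\le\mathrm{GL}_n(\mathbb Q)$ has $\log|G|=O(n\log n)$. An element of prime-power order $q$ in $G$ has $\varphi(q)\le n$ (Minkowski; see [Se]).
- Call $f$ *supermodular* if $f(X\wedge Y)+f(X\vee Y)\ge f(X)+f(Y)$. The maximizers of such a function are closed under joins. In our applications there is therefore a largest maximizer, and it is fixed by every symmetry of $f$. This is the argument of Chermak and Delgado [CD].

## 2. Proof of Theorem B

Let $\Pr(A,C)$ be the probability that uniformly random elements of $A$ and $C$ commute. The first lemma is a quantitative relative form of a theorem of P. M. Neumann [N]. Its proof combines a random choice like Lampert's [La] with B. H. Neumann's use of a largest conjugacy class.

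**Lemma 1.** Let $A\le C$ be finite groups with $\Pr(A,C)\ge2^{-\mu}$, where $\mu\ge1$. There are $a\in A$ and $A_1\le A\cap C_C(a)$ such that $\log[A:A_1]=O(\mu^2)$ and $\log|[A_1,C_C(a)]|=O(\mu)$.

*Proof.* Put $\epsilon=\Pr(A,C)$ and choose a commuting pair $(a,c)\in A\times C$ uniformly. Both $|a^C|$ and $|c^A|$ have mean $1/\epsilon$. Given $c$, the element $a$ is uniform in $C_A(c)$, and symmetrically. So we can fix $(a,c)$ such that each of
$$|a^C|,\quad |c^A|,\quad \operatorname{avg}_{x\in C_A(c)}|x^C|,\quad \operatorname{avg}_{y\in C_C(a)}|y^A|$$
is less than $4/\epsilon$.

More than half of the elements $x\in C_A(c)$ have $|x^C|<8/\epsilon$. Every element of $C_A(c)$ is a product of two of these, so it has at most $b=64/\epsilon^2$ conjugates under $C$. Likewise $|y^A|\le b$ for all $y\in C_1:=C_C(a)$. The group $A_0=C_A(c)\cap C_1$ has index at most $b$ in $A$.

Choose $x_0\in A_0$ whose $C_1$-class $\Omega$ is as large as possible. If $O\subseteq\Omega$ misses a proportion $\eta$ of $\Omega$, then by averaging some $O\cup O^y$, with $y\in C_1$, misses a proportion at most $\eta^2$. Starting from one point and iterating, we find $\lceil2\log b\rceil$ elements of $C_1$ that generate a group $K$ transitive on $\Omega$. Put $A_1=C_{A_0}(K)$. Then $\log[A:A_1]=O(\mu^2)$.

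For $x\in A_1$, the $C_1$-class of $xx_0$ contains $x\Omega$, and so equals $x\Omega$ by maximality. Hence $x^y\Omega=x\Omega$ for all $y\in C_1$. Thus $[A_1,C_1]$ stabilizes $\Omega$ under left multiplication, and has order at most $|\Omega|\le b$. ∎

**Lemma 2.** If every $2k$-generated subgroup of a finite group $G$ has order at most $2^{k^2-k-1}$, then $\Pr(G,G)\ge2^{-2k^2}$.

*Proof.* Choose an irreducible unitary representation $\rho$, of degree $d$, with probability $d^2/|G|$. Let $\tau$ be the normalized trace. Then $\mathbb E\,d^{-2}=\Pr(G,G)$, and $\mathbb E\,(\dim\rho^H)/d=1/|H|$ for every $H\le G$.

Let $H$ be generated by independent uniform elements $x_1,\dots,x_k,y_1,\dots,y_k$, and put
$$Q=\prod_{i=1}^k\frac{1+\rho(x_i)}2,\qquad R=\prod_{j=1}^k\rho(y_j)Q\rho(y_j)^{-1},\qquad q=\tau(Q^*Q)\in[0,1].$$
Since $R$ is the identity on $\rho^H$, we have $(\dim\rho^H)/d\le\tau(R^*R)$. By Schur's lemma, averaging $\tau(R^*R)$ over $y_1,\dots,y_k$ in turn gives $q^k$.

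Expanding $Q^*Q$ gives $q=2^{-k}+\eta$, where $\eta$ collects the off-diagonal terms. In each such term some $x_i$ occurs exactly once, so the group element is uniform. Hence, for fixed $\rho$, the mean of $|\eta|$ is at most $1/d$. Considering the cases $|\eta|\le2^{-k}$ and $|\eta|>2^{-k}$ shows that $q^k\le2^{k-k^2}+2|\eta|$. Therefore
$$2^{1+k-k^2}\le\mathbb E\,|H|^{-1}\le2^{k-k^2}+2\,\mathbb E\,d^{-1}.$$
So $\mathbb E\,d^{-1}\ge2^{-k^2}$, and Cauchy–Schwarz finishes the proof. ∎

We now prove Theorem B. Put $\lambda=\lceil N^{1/5}\rceil$ and let $G\le W$. A subgroup determined in a prescribed way by $t$ elements of $W$ has $2^{O(tN)}$ possibilities.

**Step 1: a normal subgroup with a short description.** This step is a quantitative argument of Bergman–Lenstra type [BL].

Choose $H\le G$ maximizing $\log|H|-\lambda d(H)$. Then $d(H)\le N/\lambda$ and
$$[\langle H,X\rangle:H]\le2^{\lambda|X|}\quad\text{for all }X\subseteq G.\tag{1}$$
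In particular, any two $G$-conjugates of $H$ meet in a subgroup of index at most $2^\lambda$ in each.

Let $g_1,g_2,\dots$ be independent and uniform in $G$. Put $H_j=H^{g_1}\cap\dots\cap H^{g_j}$ and $\delta_j=\mathbb E\log[H_j:H_{j+1}]\in[0,\lambda]$. Some $j\le4\lambda$ has $\delta_j-\delta_{j+1}\le1/4$. Write $J=H_j$ and $J_g=J\cap H^g$. For further independent uniform elements $g,y$,
$$\mathbb E\log\frac{|J|}{|J_gJ_{yg}|}=\delta_j-\delta_{j+1}\le\frac14 .$$
Fix $g_1,\dots,g_j,y$ so that the mean over $g$ is at most $1/4$. For at least three quarters of all $g$ we then have $|J_gJ_{yg}|>|J|/2$, and hence
$$J=\langle J_g,J_{yg}\rangle\le\langle H,y\rangle^g.$$
So the set $S=\{x\in G:J^x\le\langle H,y\rangle\}$ has density at least $3/4$.

The normal closure $D_0$ of $J$ in $G$ is generated by at most $N$ conjugates $J^{x_i}$. By a random choice, some $t=\lceil\log N\rceil$ translates $Sz_1,\dots,Sz_t$ cover all the $x_i$. Thus $D_0\le\langle H,y,z_1,\dots,z_t\rangle$. Since $|J|\ge2^{-4\lambda^2}|H|$, inequality (1) gives $\log[D_0:J]=O(\lambda^2)$. So $D_0$ is determined by $O(N/\lambda+\lambda^2)=O(\lambda^4)$ elements.

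**Step 2: an abelian section of $G$.** By (1) again, every $2k$-generated subgroup of $G/D_0$ has order at most $2^{2k\lambda+O(\lambda^2)}$. Lemma 2, with $k$ a large constant multiple of $\lambda$, gives $\Pr(G/D_0,G/D_0)\ge2^{-O(\lambda^2)}$. Lemma 1 then gives subgroups $D_0\le D_1\trianglelefteq G_1\le G$ such that $G_1/D_1$ is abelian and
$$\log[G:G_1]=O(\lambda^4),\qquad\log[D_1:D_0]=O(\lambda^2).$$
Thus $D_1$ is also determined by $O(\lambda^4)$ elements.

**Step 3: the pair $(D,M)$.** Put $X=N_W(D_1)/D_1$ and $A=G_1/D_1$. Choose $Y\subseteq A$ minimizing $\log|C_X(Y)|+\lambda|Y|$, and let $C=C_X(Y)\ge A$. Then $|Y|\le N/\lambda$, and $|a^C|\le2^\lambda$ for all $a\in A$.

Apply Lemma 1 with $\mu=\lambda$. We get $C_1=C_C(a)$, a subgroup $A_1\le A$, and a normal subgroup $E=[A_1,C_1]$ of $C_1$ with $\log|E|=O(\lambda)$. Put $A_2=C_{A_1}(E)$. Since $|\mathrm{Aut}\,E|\le|E|^{\log|E|}$, we have $\log[A:A_2]=O(\lambda^2)$.

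Define $D\le G^\flat\le M$ by
$$D/D_1=E,\qquad G^\flat/D_1=A_2E,\qquad M/D=Z(C_1/E).$$
The pair $(D,M)$ is determined by $D_1$, $Y$, $a$ and generators of $E$, so by $O(\lambda^4)$ elements. This gives the family $\mathcal C$ and property 1.

The preimage $G_2$ of $A_2$ has index $2^{O(\lambda^4)}$ in both $G$ and $G^\flat$. This gives property 2.

For property 3, suppose $G^\flat$ and $D_1$ are known. Then $A_2$ has index at most $|E|$ in the abelian group $Z(G^\flat/D_1)$, so it is the common kernel of $O(\lambda)$ characters. Finally, $G$ is generated by $G_2$ and $O(\lambda^4)$ elements. ∎

## 3. Abelian sections of rational linear groups

For a finite abelian group $A$, let $r_{p,j}(A)=\dim_{\mathbb F_p}p^{j-1}A/p^jA$. Then
$$\log|\mathrm{Hom}(A,B)|=\sum_{p,j}r_{p,j}(A)\,r_{p,j}(B)\log p.$$
Put $\|A\|^2=\log|\mathrm{End}\,A|$. For $B\le A$, left exactness of Hom and Cauchy–Schwarz give
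$$\|A\|\le\|B\|+\|A/B\|,\qquad \|A\|^2\le d(A)\log|A|\le\log^2|A|,\tag2$$
and also $\|A\|^2\le\|A/B\|^2+2d(B)\log|A|$.

By Birkhoff's formula [But], an abelian $p$-group with invariants $r_j$ has
$$\prod_jp^{t_{j+1}(r_j-t_j)}\binom{r_j-t_{j+1}}{t_j-t_{j+1}}_p\le\prod_{j:\,r_j>0}4p^{r_j^2/4}$$
subgroups with invariants $t_j$. Summing over the $t_j$ gives $|\mathrm{Sub}(A)|\le2^{\|A\|^2/4}|A|^3$. Hence, for every $B\le A$,
$$\log|\mathrm{Sub}(A)|\le\tfrac14\|A/B\|^2+(3+d(B))\log|A|.\tag3$$

**Lemma 3.** Let $A$ be an abelian section of a finite group $G\le\mathrm{GL}_n(\mathbb Q)$. Then $\|A\|\le n$. If some $G$-invariant lattice in $\mathbb Q^n$ has a quotient $(\mathbb Z/p)^r$ with trivial $G$-action, then
$$\log|A|\le n+0.4(n-r).$$

*Proof.* We use three known facts.

- A finite $\ell$-subgroup of $\mathrm{GL}_m(\mathbb Q)$ embeds in $C_\ell\wr S_{\lfloor m/(\ell-1)\rfloor}$ [Se]. An abelian $\ell$-section of $S_k$ has order at most $\ell^{k/\ell}$ [KP]. So abelian sections of the former group have order at most $\ell^{m/(\ell-1)}$. This is at most $2^m$, and at most $2^{0.8m}$ for odd $\ell$.
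- Characters of $\ell$-groups have rational Schur index 1 when $\ell$ is odd [Ro].
- A finite 2-subgroup of $\mathrm{GL}_k(\mathbb C)$ is generated by at most $3k/2$ elements [I].

Take a subgroup $H\le G$ minimal among those mapping onto $A$. The kernel lies in the Frattini subgroup, so $H$ is nilpotent. Decompose $\mathbb Q^n$ into irreducible $H$-modules. Filtering $H$ by the successive kernels filters $A$ by abelian sections of the irreducible images of $H$.

Suppose first that $H$ is irreducible of dimension $m$. If $H$ has prime-power order, then $\|A\|\le\log|A|\le m$. Otherwise we claim that $\|A\|\le m$ and $\log|A|\le1.4m$.

Let $\psi=\bigotimes\psi_\ell$ be an irreducible complex constituent, factored over the Sylow subgroups. It is faithful. Put $w_\ell=\psi_\ell(1)[\mathbb Q(\psi_\ell):\mathbb Q]$. The character fields are linearly disjoint, so $\prod w_\ell\le m$. For odd $\ell$ dividing $|H|$, the Sylow $\ell$-subgroup has a faithful rational representation of dimension $w_\ell\ge2$. Hence
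$$\log|A_{\rm odd}|\le0.8\sum_{\ell\text{ odd}}w_\ell\le0.8\,m/w_2.$$
If $w_2=1$, then $|A_2|\le2$, and the claim follows since $m\ge2$. If $w_2\ge2$, then $\log|A|\le m+0.4m$. Also $\psi_2(1)\le m/2$, so $d(A_2)\le3m/4$ and $\|A\|^2\le0.75m^2+0.16m^2$. This proves the claim.

In general, (2) now gives $\|A\|\le n$. Under the second hypothesis, the Hall $p'$-subgroup of $H$ fixes a subspace of dimension at least $r$. It fixes no nonzero vector in a constituent whose image is not of prime-power order. Those constituents therefore have total dimension at most $n-r$, which gives the second bound. ∎

*Remark.* A transitive nilpotent group of degree $m$ is a product of transitive $\ell$-groups whose degrees $m_\ell$ have product $m$. By [KP], its abelian sections satisfy $\|A\|\le\sum m_\ell\sqrt{\log\ell}/\ell\le m/2$. As above, all abelian sections of $S_n$ therefore have $\|A\|\le n/2$. Theorem B and (3) give $\log|\mathrm{Sub}(S_n)|\le n^2/16+o(n^2)$, and $C_2^{\lfloor n/2\rfloor}$ gives the matching lower bound.

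## 4. A short list of overgroups

We use the following consequences of the classification.

- There are at most two simple groups of any given order.
- A nonabelian simple group $S$ has $|\mathrm{Out}\,S|=O(\log|S|)$, and its Schur multiplier has order at most $|S|$.
- Such a group has at most seven generators whose Cayley graph has diameter $O(\log|S|)$ [BKL].
- There are $2^{O(\log^3t)}$ groups of order at most $t$ [Py].

**Lemma 4.** (a) There is a list of $2^{O(n\log^2n)}$ finite subgroups of $\mathrm{GL}_n(\mathbb Q)$ such that every finite subgroup is conjugate into one of them.

(b) For an integer $y\ge2$, a finite subgroup of $\mathrm{GL}_n(\mathbb Q)$ has $O(ny^{-1}\log^2n)$ composition factors whose order has a prime divisor greater than $y$.

*Proof.* First let $P\le\mathrm{GL}_m(\mathbb Q)$ be finite, irreducible and primitive. Every normal subgroup acts homogeneously, so it has a faithful irreducible complex character of degree at most $m$. A maximal abelian normal subgroup $Z$ is cyclic with $\varphi(|Z|)\le m$. Hence $|Z|\le2m^2$, and $P_0=C_P(Z)$ has index at most $m$.

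Let $F$ be the Fitting subgroup of $P_0$, and let $E$ be the product of its components. Every abelian subgroup of $P_0$ that is normal in $P$ lies in $Z$. If $F$ had class $c\ge3$, then $\gamma_{c-1}(F)$ would be such a subgroup, which is impossible. So $F$ has class at most 2 and centre $Z$, and therefore $[F:Z]\le m^2$.

We have $Z(E)\le Z$ and $E/Z(E)=S_1\times\dots\times S_k$ with the $S_i$ simple. Here $k\le\log m$, since a faithful irreducible character of $E$ is a tensor product of $k$ nonlinear factors. As $C_{P_0}(FE)=Z$,
$$|P/E|\le m\,|Z|\,|\mathrm{Aut}\,F|\,|\mathrm{Out}\,E|=2^{O(\log^2m)},$$
where we used $|\mathrm{Out}\,E|\le k!\prod|\mathrm{Out}\,S_i|$. In particular, $P$ has composition length $O(\log^2m)$.

The group $E$ is determined by the $S_i$ and one character of the Schur multiplier of their product. So it has $2^{O(m\log^2m)}$ possibilities. The group $R=P/E$ and its outer action on $E$ have $2^{O(\log^6m)}$ possibilities. The number of extensions is at most
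$$|H^2(R,Z(E))|\le|Z(E)|^{\log^2|R|}.$$
To see this, restrict to Sylow subgroups, and note that a group of order $p^a$ has a presentation with at most $a^2$ relations. Each abstract group $P$ has at most $|P|$ irreducible rational representations. So there are $2^{O(m\log^2m)}$ conjugacy classes of such $P$.

Every finite subgroup of $\mathrm{GL}_n(\mathbb Q)$ is conjugate into a product $\prod P_i\wr S_{k_i}$, where $P_i$ is irreducible and primitive of dimension $m_i$ and $\sum m_ik_i=n$. This proves (a).

For (b), let $c(G)$ count the factors in question. A primitive $P$ of dimension $m\le n$ has $c(P)\le C\log^2n$, and $c(P)=0$ unless $m\ge y$. We show by induction on the dimension $n'\le n$ that $c(G)\le2Cn'y^{-1}\log^2n$.

The function $c$ is subadditive on subdirect products, so we may assume $G$ is irreducible. Let it have $k$ primitive blocks of dimension $m$, with block group $P$ and induced permutation group $T\le S_k$. Then $c(G)\le k\,c(P)+c(T)$, and $T$ embeds in $\mathrm{GL}_{k-1}(\mathbb Q)$. If $m=1$, then $c(P)=0$ and induction applies. If $m\ge2$, then $k\le n'/2$, and each of the two terms is at most $Cn'y^{-1}\log^2n$. ∎

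## 5. Counting lattices

In this section $G$ is finite and $V$ is a rational representation of dimension $n$. A *$G$-lattice in $V$* is an invariant lattice of full rank.

Every $G$-lattice $L$ has an invariant inner product for which its shortest nonzero vectors have length 1 and span $V$. We call such an inner product *good*. To find one, following Ash [A], take an invariant inner product of minimum 1 whose shortest vectors span a subspace $U$ of largest possible dimension. If $U$ were proper, contracting $U^\perp$ would produce a shortest vector outside $U$.

For a good inner product, the transference theorem [Ba] shows that the dual lattice $L^*$ contains $n$ independent vectors of length at most $n$.

The next lemma is a form of Perelman's version of the Danzer–Grünbaum argument; see [Le].

**Lemma 5.** We have $|H^1(G,L)|\le2^{\operatorname{rank}L}$. Consequently $|\mathrm{Ext}^1_{\mathbb ZG}(L_1,L_2)|\le2^{n_1n_2}$ for $G$-lattices of ranks $n_1$ and $n_2$.

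*Proof.* Since $H^1(G,L)$ embeds in $H^1(G,L/L^G)$, we may assume $L^G=0$. Then $H^1(G,L)=L'/L$, where $L'=\{x\in V:x-gx\in L\text{ for all }g\}$.

Fix an invariant inner product. If $v$ lies in the Voronoi cell of $L$ and $x\in L'$, then
$$\langle v,x-gx\rangle\le\tfrac12|x-gx|^2=|x|^2-\langle x,gx\rangle.$$
Averaging over $g$ gives $\langle v,x\rangle\le|x|^2$. So $v/2$ lies in the Voronoi cell of $L'$, and comparing volumes gives $[L':L]\le2^n$. For the second statement, apply this to $\mathrm{Hom}(L_1,L_2)$. ∎

**Lemma 6.** (a) Some set of at most $1+\log n$ elements of $G$ has common fixed space $V^G$.

(b) If $V$ is irreducible and a subspace $U$ has codimension at least $\eta n$, then some $O(\eta^{-1}\log n)$ translates of $U$ have zero intersection.

*Proof.* (a) We may assume $V^G=0$. Let $\pi$ be the orthogonal projection onto a subspace $F$. The trace of $\pi g\pi$ has mean zero and is at least $2\dim(F\cap V^g)-\dim F$. So some $g$ has $\dim(F\cap V^g)\le\frac12\dim F$. Now iterate.

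(b) The function $F\mapsto\operatorname{avg}_g\dim(F\cap gU)-(1-\eta)\dim F$ is supermodular and $G$-invariant. Its largest maximizer is therefore $0$ or $V$, so the function is nowhere positive. Thus some $g$ has $\dim(F\cap gU)\le(1-\eta)\dim F$. Again iterate. ∎

**Lemma 7.** Suppose $V$ is generated by $r$ elements over $\mathbb QG$. There is a list of $2^{O(rn\log n)}$ pairs $L_-\subseteq L_+$ of $G$-lattices in $V$, each of index at most $n^{5n}$, such that every $G$-lattice in $V$ is isomorphic to one lying between a listed pair.

*Proof.* Give $L$ a good inner product. The nonvanishing of a suitable determinant, a nonzero polynomial of degree $n$, ensures that $r$ vectors generate $V$. So we can find generators $v_1,\dots,v_r\in L$ that are combinations of $n$ independent shortest vectors with coefficients in $\{0,\dots,n\}$. They have length at most $n^2$. Similarly, there are $w_1,\dots,w_r\in L^*$ of length at most $n^3$ that generate $V^*\cong V$.

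Put $L_-=\sum\mathbb ZGv_i$ and $L_+=(\sum\mathbb ZGw_j)^*$. Then $L_-\subseteq L\subseteq L_+$, and Hadamard's inequality gives $[L_+:L_-]\le n^{5n}$.

The integers $\langle gv_i,w_j\rangle$ determine this pair up to isomorphism. Indeed, $x\mapsto(\langle x,gw_j\rangle)_{g,j}$ embeds $V$ equivariantly in $(\mathbb QG)^r$. These integers determine the image of $L_-$, and the image of $L_+$ is the set of integer points in its span.

All invariant inner products on $V_{\mathbb R}$ are equivalent under $\mathrm{Aut}_G(V_{\mathbb R})$. So we may regard the $v_i$ and $w_j$, for every $L$, as vectors in one fixed Euclidean $G$-space. Cover its ball of radius $n^3$ by $2^{O(n\log n)}$ sets of diameter less than $1/(2n^3)$. The sets containing the $2r$ vectors determine all the integers $\langle gv_i,w_j\rangle$. Finally, list one pair in $V$ of each resulting isomorphism type. ∎

**Lemma 8.** If $V$ is irreducible, it contains at most $2^{n^2/4+o(n^2)}$ isomorphism classes of $G$-lattices, uniformly in $G$.

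*Proof.* By Lemma 7 we may assume $n$ is large. We may also assume $G\le\mathrm{GL}(V)$. Put $k=\lfloor n^{1/5}\rfloor$.

The mean of $(\operatorname{tr}g)^2$ is $\dim\mathrm{End}_G(V)\le n$. By Chebyshev's inequality and a union bound, there are $g_1,\dots,g_k\in G$ with $|\operatorname{tr}(g_a^{-1}g_b)|\le n/(2k)$ for $a\ne b$. A signed sum $\theta$ of $j\ge1$ distinct $g_a$ has operator norm at most $j$ and satisfies $\operatorname{tr}\theta^*\theta\ge jn/2$. So its rank is at least $n/(2j)$. By Lemma 6(b), some $t=O(j\log n)$ conjugates $\theta_1,\dots,\theta_t$ of $\theta$ have no common kernel.

*A reduction step.* Suppose a $G$-lattice $L$ lies between known lattices $\Lambda_1\subseteq\Lambda_2$ of index at most $2^N$, with $\Lambda_1$ invariant. Let $\lambda\geq1$, and let $\Theta$ be a set of at least $2^{\lambda+1}$ subset sums of the $g_a$.

By a greedy choice, $\Lambda_1$ and at most $N/\lambda$ elements of $L$ generate a $G$-lattice $D$ such that every cyclic submodule of $L/D$ has order at most $2^\lambda$. Two random members of $\Theta$ agree on any given element of $L/D$ with probability at least $2^{-\lambda}$. So the difference $\theta$ of some two distinct members kills a subgroup of index at most $2^{\lambda+1}$ in $L/D$. The same holds for its conjugates $\theta_i$.

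Put $M=\{x\in V:\theta_ix\in D\text{ for all }i\}$. Then $[L+M:M]\le2^{t(\lambda+1)}$, and $L$ lies between $D$ and $L+M$. If $N=O(n\log n)$ and $\lambda,j\le\log^{O(1)}n$, this new pair has at most
$$2^{N^2/\lambda+n\log^{O(1)}n}$$
possibilities.

*First application.* Start from a pair given by Lemma 7 with $r=1$. Take $\lambda=\lceil\log^3n\rceil$, and let $\Theta$ consist of all subset sums of $g_1,\dots,g_{\lambda+1}$. The invertible operator $\sum\theta_i^*\theta_i$ comes from $\mathbb ZG$ and maps $M$ into $D$. Hence $[M:D]\le(tj^2)^n$, and the new pair has $N=O(n\log\log n)$.

*Second application.* Take $\lambda=\lfloor\log k\rfloor-1$ and $\Theta=\{g_1,\dots,g_k\}$. Now $\theta=g_a-g_b$. So $M/D=(V/D)^K$, where $K$ is generated by $t$ conjugates of $g_b^{-1}g_a$ and $V^K=0$. Lemma 5 gives $[M:D]\le2^n$.

We have obtained $2^{o(n^2)}$ pairs, each of index at most $2^{n+o(n)}$. The lemma follows from (2) and (3). ∎

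**Proposition 9.** Every $V$ of dimension $n$ contains at most $2^{n^2/2+O(n)}$ isomorphism classes of $G$-lattices.

*Proof.* Fix a composition series of $V$, with factors of dimensions $n_i$. By Lemma 8, the lattice induced in the $i$th factor has at most $2^{n_i^2/2+O(1)}$ possible isomorphism classes. By Lemma 5, the successive extensions have at most $2^{\sum_{i<j}n_in_j}$ possibilities. ∎

## 6. Second cohomology

For a $G$-lattice $L$ we have $H^2(G,L)=H^1(G,V/L)=H^1(G,T)$, where $T=V_{\mathbb R}/L$.

If a finite group $Q$ acts continuously on a closed subgroup $B$ of an $n$-torus, then
$$|H^1(Q,B)|\le|Q|^n.\tag4$$
Indeed, restriction to Sylow subgroups and inflation–restriction reduce this to $Q=C_p$. In that case $H^1(Q,B)$ is a subquotient of the torus that is killed by $p$.

**Lemma 10.** Let $G\le\mathrm{GL}(L)$ be finite, with $L$ of rank at most $n$, and let $y\ge2$ be an integer.

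(a) The part of $H^2(G,L)$ at primes $p\le y$ is killed by an integer $e=e(n,y)$ with $\log e=O(y\log^3n)$.

(b) The part at primes $p>y$ has order $2^{O(n^2y^{-1}\log^3n)}$.

*Proof.* (a) Let $P$ be a Sylow $p$-subgroup. Its exponent $q$ is at most $2n$. It suffices to show that $q^{O(\log^2n)}$ kills $H^2(P,L)$.

The group $P$ is monomial over $\mathbb C$, so its derived length is at most $1+\log n$. Filter $L$ by the fixed lattices of the derived subgroups $P^{(i)}$. We show that $q^{O(\log n)}$ kills $H^2(P,M)$ for each factor $M$.

If the action on $M$ is trivial, then $H^2(P,M)=\mathrm{Hom}(P,M\otimes\mathbb Q/\mathbb Z)$ is killed by $q$. Otherwise, for some $i$, the subgroup $P^{(i+1)}$ acts trivially and $A=P^{(i)}/P^{(i+1)}$ has no nonzero fixed vector.

By Lemma 6(a), $M$ has an $A$-invariant filtration of length $O(\log n)$ such that, on each factor, some $a\in A$ has no nonzero fixed vector. On that factor $1+a+\dots+a^{q-1}=0$, while $a$ acts trivially on cohomology. So $q^{O(\log n)}$ kills every $H^j(A,M)$. By the Hochschild–Serre spectral sequence, such a power also kills $H^2(P/P^{(i+1)},M)$. Since $H^1(P^{(i+1)},M)=0$, the sequence
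$$H^2(P/P^{(i+1)},M)\to H^2(P,M)\to H^2(P^{(i+1)},M)$$
is exact. Its last term is killed by $q$, and (a) follows.

(b) Take a composition series $(G_j)$, with factors $F_j=G_j/G_{j-1}$. By inflation–restriction, $H^1(G,T)$ is filtered by subgroups of the groups $H^1(F_j,T^{G_{j-1}})$. Only the factors counted in Lemma 4(b) contribute at primes greater than $y$. So it suffices to bound each of these groups by $2^{O(n\log n)}$. For cyclic $F_j$ this follows from (4).

For nonabelian $F_j$, choose at most seven generators with Cayley diameter $\delta=O(n\log n)$, and give $L$ a good inner product. Cover $T$ by $2^{O(n\log n)}$ sets of diameter at most $1/(4\delta)$. Suppose two cocycles take each generator into the same set. Their difference is then everywhere within $1/4$ of zero.

Inflate this difference to $G_j$ and lift its values to vectors of length at most $1/4$. The coboundary of the lift takes values in $L$ of length less than 1, so it vanishes. Since $H^1(G_j,V_{\mathbb R})=0$ and inflation is injective, the two cocycles are cohomologous. ∎

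## 7. The upper bounds in Theorem A

Theorem B, Lemma 3 and (3) show that every finite $\widehat G\le\mathrm{GL}_n(\mathbb Q)$ satisfies
$$\log|\mathrm{Sub}(\widehat G)|\le\tfrac14n^2+O\big((n\log n)^{9/5}\big).\tag5$$
Together with Lemma 4(a), this gives the upper bound for $\mathrm{Ge}(n)$.

A crystallographic group is determined by a triple $(G,L,\alpha)$. Here $G\le\mathrm{GL}_n(\mathbb Q)$ is finite, $L$ is a $G$-lattice in $V=\mathbb Q^n$, and $\alpha\in H^2(G,L)$.

Put $\kappa=\lceil n^{1/19}\rceil$. Call a factor *negligible* if it is at most $2^{O(n^{39/20})}$. Note that $2^{n^{37/19}\log^{O(1)}n}$ is negligible.

**Step 1: splitting $V$.** The function $H\mapsto\dim V^H+\kappa\log|H|$ on $\mathrm{Sub}(G)$ is supermodular. Its largest maximizer $K$ is normal, and $\log[G:K]\le n/\kappa$.

Write $V=V_0\oplus V_1$ as $G$-modules, with $V_0=V^K$. Put $z=\dim V_0$ and $u=\dim V_1$. The group $K$ acts faithfully on $V_1$, and maximality gives
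$$\dim V_1^H\le\kappa\log[K:H\cap K]\quad\text{for all }H\le G.\tag6$$
After conjugation, $V_0=\mathbb Q^z$, $V_1=\mathbb Q^u$ and $G\le\widehat G_0\times\widehat G_1$, with both factors taken from the lists of Lemma 4(a). The number of these choices is negligible. Put $L_0=L\cap V_0$, and let $L_1$ be the projection of $L$ to $V_1$.

**Step 2: trapping $L_1$.** Apply (6) to the kernel of an $m$-dimensional irreducible constituent of $V_1$. That kernel has index $2^{O(m\log m)}$, so the constituent has multiplicity $O(\kappa\log n)$. Hence $V_1$ is generated by $O(\kappa\log n)$ elements.

By Lemma 6(a), applied to $\mathrm{End}(V_1)$, some $H\le G$ with $d(H)=O(\log n)$ has $\mathrm{End}_H(V_1)=\mathrm{End}_G(V_1)$. Then $\mathbb QH$ and $\mathbb QG$ have the same image in $\mathrm{End}(V_1)$. Apply Lemma 7 to $H$. After applying a $G$-automorphism of $V_1$, we have
$$L_-\subseteq L_1\subseteq L_+,\qquad\log[L_+:L_-]=O(n\log n).$$
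The number of choices for $H$, $L_-$ and $L_+$ is negligible.

We next replace $L_\pm$ by $G$-invariant lattices. Define $\operatorname{dist}(X,U)=\log[X+U:X\cap U]$. There are $2^{O(tn)}$ lattices within distance $t$ of a given one.

Start with $U=L_-$. While some $g\in G$ has $[U+gU:U]>2^{\sqrt n}$, replace $U$ by $U+gU$. This stops after $O(\sqrt n\log n)$ steps, each specified by an element of $\widehat G_1$. Since $\det g=\pm1$, we then have $\operatorname{dist}(U,gU)\le2\sqrt n$ for all $g$.

The function $X\mapsto-\operatorname{avg}_g\operatorname{dist}(X,gU)$ on finite-index sublattices of $L_1$ is supermodular and $G$-invariant, and it has finitely many maximizers. Its largest maximizer $\Lambda_-$ is $G$-invariant. Therefore
$$\operatorname{dist}(\Lambda_-,U)=\operatorname{avg}_g\operatorname{dist}(\Lambda_-,gU)\le2\sqrt n.$$
Apply the same argument to $L_+^*\subseteq L_1^*$. We obtain $G$-lattices
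$$\Lambda_-\subseteq L_1\subseteq\Lambda_+,\qquad\log[\Lambda_+:\Lambda_-]=O(n\log n).$$
They come from a list of negligible size that does not depend on $G$.

**Step 3: a finite ambient group.** Let $\beta\in H^2(K,L_1)$ be the image of $\alpha$. Write $\beta=\beta'+\beta''$, where $\beta'$ is the part at primes at most $\kappa$. By Lemma 10(a), with $e=e(n,\kappa)$, the class $\beta'$ is represented by a cocycle $c:K\to e^{-1}L_1/L_1$.

Let $\widehat G'$ be the stabilizer of both $\Lambda_-$ and $\Lambda_+$ in $\widehat G_1$. Put
$$W=(e^{-1}\Lambda_+/\Lambda_-)\rtimes\widehat G',\qquad Y=\{(x+\Lambda_-,g):g\in K,\ x\in c(g)\}\le W.$$
The number of choices for the data defining $W$ is negligible. We have $\log|W|\le N$ with $N=O(\kappa n\log^3n)$. The subgroup $Y$ determines $K$, $L_1$ and $\beta'$.

**Step 4: recovering the group from $Y$.** Given $Y$, the remaining choices are as follows.

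- The class $\beta''$ has negligibly many choices, by Lemma 10(b).
- The group $G$ is generated by $K$ and at most $n/\kappa$ elements of $\widehat G_0\times\widehat G_1$. So it has negligibly many choices.
- The $G$-module $L_0$ has at most $2^{z^2/2+O(z)}$ choices, by Proposition 9.
- The extension $L$ of $L_1$ by $L_0$ has at most $2^{uz}$ choices, by Lemma 5.
- The class $\alpha$ lies in a given fibre of $H^2(G,L)\to H^2(K,L)\to H^2(K,L_1)$. The first map has kernel $H^1(G/K,T^K)$, which is negligible by (4). The kernel of the second is a quotient of $H^2(K,L_0)=\mathrm{Hom}(K,\mathbb Q/\mathbb Z)^z$.

So, up to a negligible factor, each $Y$ arises from at most
$$2^{z^2/2+uz}\,|K^{\rm ab}|^z\tag7$$
crystallographic groups.

**Step 5: counting $Y$.** Apply Theorem B to $W$. Since $\kappa sN=O(n^{37/19}\log^{O(1)}n)$, the factor $2^{\kappa sN}$ is negligible. We may therefore fix $(D,M)\in\mathcal C$ and count those $Y$ from Step 3 with $D\le Y^\flat\le M$. Assume there is at least one.

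Let $K_M$ be the image of $M$ in $\widehat G'$. Then $[K:K\cap K_M]\le2^s$, so (6) gives $\dim V_1^{K_M}\le\kappa s$.

Let $\Lambda_D/\Lambda_-$ and $\Lambda_M/\Lambda_-$ be the translation subgroups of $D$ and $M$. Put $A=M/D$ and $B=\Lambda_M/\Lambda_D\le A$. Then $A/B$ is an abelian quotient of $K_M$, so $\|A/B\|\le u$ by Lemma 3.

Since $A$ is abelian, $B\subseteq(V_1/\Lambda_D)^{K_M}$. Consider the exact sequence
$$V_1^{K_M}\to(V_1/\Lambda_D)^{K_M}\to H^1(K_M,\Lambda_D),$$
and let $B_0$ be the kernel of the second map on $B$. Then $d(B_0)\le\kappa s$, and $|B/B_0|\le2^u$ by Lemma 5.

Write $d(B/B_0)=u-w$, where $0\le w\le u$. By (2),
$$\|B/B_0\|\le\sqrt{u(u-w)}\le u-\tfrac12w,\qquad\|A/B_0\|\le2u-\tfrac12w.$$
By (3) and Theorem B, the number of subgroups $Y$ is, up to a negligible factor, at most
$$2^{(u-w/4)^2}\le2^{u^2-7w^2/16}.\tag8$$

For some prime $p$, the lattice $\Lambda_M$ has a quotient $(\mathbb Z/p)^{u-w}$ with trivial $K_M$-action. The image of $K\cap K_M$ in $K^{\rm ab}$ is an abelian section of $K_M$ and has index at most $2^s$. So Lemma 3 gives
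$$\log|K^{\rm ab}|\le s+u+0.4w.\tag9$$

Combine (7), (8) and (9). Up to $O(n^{39/20})$, the logarithm of the number of crystallographic groups belonging to $(D,M)$ is at most
$$u^2-\tfrac7{16}w^2+\tfrac12z^2+2uz+0.4wz=n^2-\left(\tfrac7{16}w^2-0.4wz+\tfrac12z^2\right).$$
The quadratic form in parentheses is positive definite. Hence $\log\mathrm{Cr}(n)\le n^2+O(n^{39/20})$.

**Step 6: arithmetic classes.** These correspond to pairs $(G,L)$, so take $\alpha=0$. We ignore negligible factors.

By (5), there are at most $2^{u^2/4}$ choices for $K\le\widehat G_1$. For fixed $(D,M)$, the translation lattice of $Y^\flat$ has at most $|\mathrm{Sub}(B)|$ choices, which is at most $2^{u^2/4}$ by (3). The lattice $L_1$ is within distance $2s$ of it. Given $K$ and $L_1$, Step 4 leaves at most $2^{z^2/2+uz}$ choices for $(G,L)$. The total is $2^{u^2/2+uz+z^2/2}=2^{n^2/2}$, as required.

## 8. Lower bounds and the corollary

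Like Schwarzenberger, we use diagonal point groups. Let $D_\infty$ be generated by $x\mapsto-x$ and $x\mapsto x+1$. These generators identify $D_\infty/2\mathbb Z$ with $\mathbb F_2^2$. For a subspace $C\le(\mathbb F_2^2)^n$, its preimage $\Gamma_C\le D_\infty^n$ is crystallographic.

Call $C$ *generic* if its $n$ coordinate sign characters are nontrivial and distinct. There are at least $2^{d(2n-d)}$ subspaces of dimension $d$, and the proportion that are not generic is at most $n^22^{-d}$.

For generic $C$ and $C'$, an isomorphism $\Gamma_C\to\Gamma_{C'}$ is induced by an affine map, by Bieberbach's theorem. This map permutes the coordinate directions, so its coordinates have the form $a_ix_{\sigma(i)}+b_i$. Projecting to each coordinate shows that $a_i\in\pm\{\frac12,1,2\}$ and $b_i\in\frac14\mathbb Z$. Only $b_i$ modulo 2 matters. So each isomorphism class contains at most $48^nn!$ generic groups $\Gamma_C$.

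Taking $d=n$ gives $\log\mathrm{Cr}(n)\ge n^2-O(n\log n)$.

Next take $C=C_1\times C_2$, where $C_1$ is a space of signs and $C_2$ is a space of translations, each of dimension $\lfloor n/2\rfloor$. These groups are split extensions, and almost all are generic. So $\log\mathrm{Ar}(n)\ge n^2/2-O(n\log n)$.

Finally, rationally conjugate subgroups of $\{\pm1\}^n$ are conjugate by a permutation matrix. So $\log\mathrm{Ge}(n)\ge n^2/4-O(n\log n)$. This completes the proof of Theorem A. ∎

**Proof of Corollary (a).** The upper bound follows from Theorem A. The group $\Gamma_C$ is torsion-free if every nonzero element of $C$ has a coordinate equal to the class of the odd translations. Only $3^n$ vectors have no such coordinate. So for $d=\lfloor n\log(4/3)\rfloor-1$, at least half of the $d$-dimensional subspaces give torsion-free groups. Now
$$d(2n-d)=\log(4/3)\,\log3\cdot n^2-O(n),$$
and $\log(4/3)\log3>0.657$. ∎

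**Proof of Corollary (b).** By [RT, §1], we must count isomorphism classes of pairs $(\Gamma,\Delta)$, where $\Gamma$ is crystallographic of dimension $n$ and $\Gamma/\Delta$ is infinite cyclic or infinite dihedral. The products $\Delta\times\mathbb Z$ give $\mathrm{Cr}(n-1)$ pairs. It remains to show that each $\Gamma$ has $2^{O(n\log n)}$ such subgroups $\Delta$ up to automorphism.

The subgroup $\Delta$ is the kernel of the action of $\Gamma$ on the quotient of $\mathbb R^n$ by the span of $\Delta\cap L$. This span is the kernel of a functional that transforms by a sign character $\chi$ of $G$. There are at most $n$ choices for $\chi$. Let $L_\chi$ be the $\chi$-eigenlattice of $L$. The functional is determined by its restriction to $L_\chi$, which we scale to a primitive vector $v\in L_\chi^*$.

The extension $L_\chi\to\Gamma\to\Gamma/L_\chi$ is classified by a homomorphism $\phi:L_\chi^*\to H^2(\Gamma/L_\chi,\mathbb Z_\chi)$. Its image $F$ restricts to zero on $L/L_\chi$. By (4) and Lemma 5,
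$$|F|\le|H^2(G,\mathbb Z_\chi)|\cdot|H^1(G,\mathrm{Hom}(L/L_\chi,\mathbb Z_\chi))|\le2^n|G|.$$
Every automorphism of $L_\chi$ that preserves $\phi$ extends to an automorphism of $\Gamma$ inducing the identity on $\Gamma/L_\chi$.

Complete $v$ to a basis of $L_\chi^*$. The other basis vectors map to a generating tuple of $F/\langle\phi(v)\rangle$. Such tuples form at most $|F|$ orbits under integral changes of basis [DG]. If $v$ and $v'$ have the same image in $F$ and give the same orbit, they extend to bases with identical images under $\phi$. They are then related by an automorphism preserving $\phi$. So there are at most $n(2^n|G|)^2=2^{O(n\log n)}$ classes of subgroups $\Delta$. ∎
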